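# Level spacings of rectangular tori, with and without a point scatterer

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Berry–Tabor conjecture for rectangles, in measure with respect to the aspect ratio: the eigenvalues have Poisson local statistics and exponentially distributed gaps. For a strongly coupled point scatterer on a rectangular torus, we deduce the intermediate spacing law of Bogomolny, Gerland and Schmit. We also obtain the exponential gap law, in measure, for $\alpha n^2$ modulo one. The proofs use Vojta's height inequality, established in a recent preprint of OpenAI.

## 1. Introduction

### 1.1. Background

Berry and Tabor [BT] conjectured that the energy levels of a typical integrable system look locally like a Poisson process. The standard test case is the rectangle. Rescaled to mean spacing one, its Neumann eigenvalues $n_1\le n_2\le\dots$ are the numbers
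$$\frac{\pi}{4\sqrt\alpha}(\alpha k^2+l^2),\qquad k,l\ge0 .$$
For irrational $\alpha$ these are also the distinct eigenvalues of a rectangular torus.

Šeba [Se] found numerically that adding one point scatterer makes the levels repel, although the classical motion is essentially unchanged. Much can be proved about the perturbed eigenfunctions from interlacing alone, as in Yesha's work on small scale equidistribution [Y]. The spacing law of the perturbed eigenvalues, however, depends on the full local statistics of the $n_j$. In this paper we determine both.

### 1.2. Poisson statistics

Sinai [Si] and Major [Ma] proved Poisson laws for lattice points near rough random curves, which carry infinitely many random parameters. For flat tori, the published results concern correlations of bounded order. The pair correlation is Poissonian for almost every two-dimensional torus (Sarnak [Sa]) and for Diophantine rectangles (Eskin, Margulis and Mozes [EMM]); see [KMW] for three dimensions. Aistleitner, Blomer and Radziwiłł [ABR] evaluated the triple correlation on average over all two-dimensional tori, and deduced that gaps of size $2.006$ occur infinitely often.

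The sequence $\alpha n^2$ modulo one is in a similar state. Its pair correlation is known (Rudnick and Sarnak [RS], Hille [H]). Its gap law is known along subsequences for certain very well approximable $\alpha$ [RSZ]. For higher correlations of $\alpha n^d$ with $d$ large, see [LRT].

### 1.3. Toral point scatterers

Let $\alpha$ be irrational, and let $\mathcal N(t)=t+O(\sqrt t+1)$ be one quarter of the number of toral eigenvalues up to $t$, counted with multiplicity. Put
$$F_\alpha(\lambda)=\lim_{Y\to\infty}\Big(\int_{[0,Y]}\frac{d\mathcal N(t)}{t-\lambda}-\log\frac Y\lambda\Big).$$
For a fixed self-adjoint extension, the positive new eigenvalues solve $F_\alpha(\lambda)=\log\lambda+\mathrm{const}$, and they clump with the $n_j$ (Rudnick and Ueberschär [RU]). Level repulsion is expected at *strong coupling* [Sh], where the equation is
$$F_\alpha(\lambda)=\gamma$$
for a fixed $\gamma\in\mathbb R$. For $j\ge2$ this has exactly one solution $\lambda_j\in(n_j,n_{j+1})$.

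Let $\Pi$ be a Poisson process of unit intensity, and consider the equation
$$\lim_{Y\to\infty}\sum_{x\in\Pi\cup\{0\},\ |x|\le Y}\frac1{x-w}=\gamma .$$
Let $P_\gamma$ be the law of the distance between its two solutions adjacent to $0$. This is the prediction of Bogomolny, Gerland and Schmit [BGS], who took the Poisson property as a hypothesis. For the cubic three-torus, whose spectrum is arithmetic, see Lutsko [L].

### 1.4. Statement of the main results

Fix a compact interval $I\subset(0,\infty)$.

**Theorem 1.1.** *Let $\alpha\in I$ and $E\in[N,2N]$ be independent and uniformly distributed. As $N\to\infty$, the point process $\{n_j-E\}$ converges in law to $\Pi$. Moreover, for every $s>0$,*
$$\frac1N\#\{j\le N:\ n_{j+1}-n_j\le s\}\to1-e^{-s}$$
*in measure on $I$.*

In particular, the gaps of almost every rectangle are unbounded.

**Theorem 1.2.** *The empirical distribution of $\lambda_{j+1}-\lambda_j$, $j\le N$, converges weakly to $P_\gamma$, in measure on $I$. The limit satisfies $P_\gamma[0,s]=O_\gamma(s^2)$.*

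**Theorem 1.3.** *The distribution of the gaps between the fractional parts of $\alpha n^2$, $n\le N$, multiplied by $N$, converges to the exponential law in measure with respect to $\alpha\in[0,1]$.*

We do not prove convergence along all $N$ for almost every fixed $\alpha$. Our arithmetic input is the following case of Vojta's conjecture [V].

**Theorem V** ([OAI, Theorem A], empty-boundary case; see [B]). *Let $Y$ be a smooth projective variety over $\mathbb Q$, let $A$ be an ample divisor, and let $\epsilon>0$. Then $h_{K_Y}(P)\le\epsilon h_A(P)+O(1)$ for all $P\in Y(\mathbb Q)$ outside a proper Zariski closed set.*

We use this recent result as a black box, on the strength of its citation in [B]. All three theorems depend on it.

The proof avoids higher correlations. As $\alpha$ varies, each level traces a line in the $(\alpha,E)$ plane. Stationarity of these lines does not force them to be Poisson, as Kallenberg's lattice example shows [Ka]. We prove that they are Poisson unless their pattern in a ball of radius $M$ can be partly predicted from $O(\log M)$ bits (Proposition 2.3). Such a prediction would make many pairs of thin annuli contain matching lattice points. Theorem V converts a matching into a coincidence between jets of integral curves, and equidistribution on a nilmanifold shows that such coincidences are rare.

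Several ideas are borrowed. Fibre powers are used as in [CHM] and [B], and our free points are modelled on Peyre's [P]. Section 5 is a minimal counterexample argument in the spirit of [KM], with a covering step like those used for attractors [T].

## 2. Configurations of lines

### 2.1. Regular configurations

We work in a countably saturated ultrapower and use Loeb measure, S-integrability (uniform integrability), Keisler's Fubini theorem and overspill; see [AFHL]. Standard parts are taken without comment, and $a\approx b$ means that $a-b$ is infinitesimal. Implied constants are standard.

Fix a measure $\mu$ on $[0,1]$ with bounded density, and $g\in C_c^\infty(\mathbb R)$ with $0\le g\le\frac12$. A *line* is a pair $\ell=(x,v)$ with $0\le v\le1$. Its offset from a point $u$ of the plane is
$$\ell(u)=x+vu_2-u_1 .$$

A *frame* consists of a centre, which we move to $0$, and an unlimited scale $M$. Its points are the $u$ with $u/M$ limited, and it carries the Loeb measure of $du/M^2$. We write $\omega$ for the standard part of $u/M$, and $\overline F(\omega)$ for the conditional expectation of $F$ given $\omega$.

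A *configuration* is an internal finite measure $\rho$ on lines. Let $\xi_u$ be the standard part of its image under $\ell\mapsto(\ell(u),v)$. We call $\rho$ *regular* if:

- **(R1)** $\rho\{|\ell(u)|\le1\}^2$ is S-integrable on each bounded part of the frame.
- **(R2)** For almost every $u$, $\xi_u([-r,r]\times J)/2r\to\mu(J)$ as $r\to\infty$, for all intervals $J$.
- **(R3)** For almost every $u$, $\xi_u(\mathbb R\times\{v\})\le1$ for all $v$.

Put $S_\rho(u)=\int g(\ell(u))\,d\rho$. Project $g(x)\,d\xi_u$ to the $v$-axis, and let $\rho_v\le\frac12$ be the atoms and $\rho^c$ the diffuse mass of the projection. These are functions of $u$, and so is
$$\Phi_\rho=e^{-\rho^c}\prod_v(1-\rho_v).$$

Two lines are in the same *cluster* if $x-x'$ and $M(v-v')$ are limited. Let $\nu$ be a finite sum of regular configurations. A *line field* is a function
$$F(u)=\int c(\ell,\ell(u),\omega_2)\,d\nu(\ell),$$
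where $c(\ell,s,\tau)$ is bounded, measurable for the product of the Loeb and Borel $\sigma$-algebras, and vanishes for large $|s|$. Let $F_v$ be the contribution of the lines of slope $\approx v$. The *density* $h(\cdot,\cdot,\tau)$ of $F$ is the density of the image of $M^{-1}(\int c\,ds)\,d\nu$ under $\ell\mapsto(x/M,v)$. It is bounded, by (R2).

**Lemma 2.1.** (1) *For almost every $u$, almost every pair of lines at limited distance from $u$ with $v\approx v'$ lies in one cluster.*

(2) *Line fields satisfy*
$$\overline F(\omega)=\int_0^1h(\omega_1-v\omega_2,v,\omega_2)\,dv,\qquad \overline{FF'}=\overline F\,\overline{F'}+\overline{\textstyle\sum_vF_vF'_v}.\tag{2.1}$$

*Proof.* The parallelogram $|\ell(u)|,|\ell'(u)|\le r$ has area $4r^2/|v-v'|$. If $|v-v'|\ge L/M$, the parallelogram with $L$ in place of $r$ has diameter $O(M)$. So the mean number of pairs within distance $r$ of $u$ with $L/M\le|v-v'|\le\theta$ is $\ll(r/L)^2$ times the mean number within distance $L$. By (R1), (R2) and the mean ergodic theorem, this is $\ll r^2(\theta+o(1))$ as $L\to\infty$. This proves (1).

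For (2), we may assume by density that $c$ is a product of an internal function of $\ell$ and continuous functions of $s$ and $\tau$. Integrate against a continuous function of $\omega$. The first identity is immediate. For two lines of different slopes, use their offsets as coordinates around the crossing point. This shows that the contributions of two separated intervals of slopes are uncorrelated given $\omega$. Exhausting $\{v\ne v'\}$ by such pairs of intervals gives the second identity. ∎

By (1), the atom $\rho_v$ belonging to a line $\ell$ is the value at $(\ell(u),\omega_2)$ of the *profile* of its cluster $[\ell]$,
$$p_\rho(s,\tau)=\int_{[\ell]}g\big(s+x'-x+M(v'-v)\tau\big)\,d\rho(\ell').$$
Hence $\sum_v\Psi(\rho_v,\rho'_v,\dots)$ is a line field whenever $|\Psi|\ll\rho_v+\rho'_v+\cdots$. Each cluster contributes $\int\Psi(p_\rho,p_{\rho'},\dots)\,ds$ to its density.

Also, by (2.1) and (R3), the average of a line field over $u+[-r,r]\times\{0\}$ has conditional variance $O(1/r)$. These averages therefore converge to $\overline F$.

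**Lemma 2.2.** *Suppose that on some frame a statement holds for almost every $u$, or a function is S-integrable. Then, for almost every $u^0$, the same is true on all smaller frames containing $u^0$.*

*Proof.* Apply the Hardy–Littlewood maximal inequality to internal sets of small measure covering the exceptional set, or to the tails of the function. ∎

### 2.2. Unpredictable families

A *family* is an internal probability distribution on a hyperfinite set of regular configurations. We write $\mathbf E$ and $\mathbf P$ for expectation and probability, $m=\mathbf E\rho$ for the mean, and $m_A$ for the mean of an internal subfamily $A$. Means are regular, by convexity.

Let $\phi$ be a probability density at the scale of the frame. It will be either the normalized indicator of a ball or one of the nodes of Section 5.2. Put
$$\langle F\rangle=\int F\phi,\qquad(\rho,\rho')=\langle S_\rho S_{\rho'}\rangle,\qquad\|\rho\|^2=(\rho,\rho),$$
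with a subscript $\phi$ when needed. All regular configurations have the same $\overline{S_\rho}$. Hence (2.1) gives
$$\|\rho-\rho'\|^2\approx\Big\langle\sum_v(\rho_v-\rho'_v)^2\Big\rangle .\tag{2.2}$$

A family is *unpredictable* if $\sum_A\mathbf P(A)\|m_A-m\|^2\approx0$ for every internal partition into $M^{O(1)}$ parts $A$.

**Proposition 2.3.** *If a family is unpredictable on a ball, then $\mathbf E\Phi_\rho=\Phi_m$ almost everywhere on that ball.*

This is proved in Section 5.

## 3. Proof of Theorem 1.1

### 3.1. Preliminary lemmas

Let $N$ be unlimited, $X=\sqrt N$ and $\varrho=\pi/(4\sqrt\alpha)$. For $T=(\alpha,E)$ and $z=(k,l)$ with $k,l\ge1$, put
$$x_T(z)=\varrho(\alpha k^2+l^2)-E,\qquad v_T(z)=\varrho\alpha k^2/E .$$
Fix $\epsilon_0>0$. The *points of $T$* are the $z$ with $\epsilon_0\le v_T\le1-\epsilon_0$ and $|x_T|\le X$. They satisfy $k,l\asymp X$. Let $\rho_T$ be the counting measure on the corresponding lines, and let $\mu$ be the restriction of $dv/(\pi\sqrt{v(1-v)})$ to $[\epsilon_0,1-\epsilon_0]$.

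We take $T$ uniformly from a grid of mesh $N^{-10}$ in $I\times[N,2N]$. The discretization affects none of the estimates below.

Let $M\le N^{1/20}$ be unlimited. Then
$$x_T+v_Tu_2-u_1=\varrho\big(\alpha(1+u_2/E)k^2+l^2\big)-(E+u_1).$$
Thus moving $u$ within the frame amounts, up to factors $1+o(1)$, to a small change of $T$ with Jacobian $1+o(1)$. In particular, the law of $\xi_u$ does not depend on $u$.

**Lemma 3.1.** *Almost every $\rho_T$ is regular.*

*Proof.* The map $z\mapsto(x_T,v_T)$ carries $dk\,dl$ asymptotically to $dx\,d\mu$, which is therefore the intensity.

Two distinct points can both have limited $x_T$ only if $|l-l'|\asymp|k-k'|$, and they do so with probability $\ll(NX|k-k'|)^{-1}$. So the pairs with $|k-k'|\le\theta X$ contribute $O(\theta)$ to the second factorial moment. The other pairs form a Riemann sum. It follows that the second factorial moments tend to those of a Poisson process.

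By Fatou's lemma, the second factorial moment measure of $\xi_u$ is at most $(dx\,d\mu)^2$. This gives (R2) and (R3). The law of $\xi_u$ is invariant under the maps $x\mapsto x+vu_2-u_1$, which translate two points of different slopes independently. As Davidson and Krickeberg observed (see [Ka]), the moment measure is then of the form $dx\,dx'\,d\mu_2$, and (R2) forces $\mu_2=\mu\otimes\mu$. So no second moment is lost in the limit, which gives (R1). ∎

Put $\theta=M^{-1/2}$ and $\Lambda_T=(\theta x_T,\ v_T/\theta)$. Then $|\det d\Lambda_T|\asymp1$. Call a point $z$ of $T$ *free* if
$$\|d\Lambda_T(z)\,U\|\le\log N\quad\text{for some }U\in\mathrm{SL}_2(\mathbb Z).\tag{3.1}$$

**Lemma 3.2.** *For standard $C$, the expected number of points with $|x_T|\le CM$ that are not free is $o(M)$.*

*Proof.* Put $\epsilon=1/\log N$. If $z$ is not free, the lattice $d\Lambda_T(z)\mathbb Z^2$ has a nonzero vector of length $O(\epsilon)$. So some integers satisfy $0<|h_1|\ll\epsilon\theta X$ and $|\alpha kh_1+lh_2|\ll\epsilon/\theta$. For fixed $z$, this confines $\alpha$ to a set of measure $O(\epsilon^2)$. Given $z$ and $\alpha$, the event $|x_T|\le CM$ has probability $O(M/N)$. ∎

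The following proposition is proved in Section 4.

**Proposition 3.3.** *Let $R,C$ be standard, and let $M=N^\sigma$ with $\sigma>0$ standard and sufficiently small in terms of $R$. Let $T,T'$ be independent. With probability at least $1-M^{-R}$, there are fewer than $M/C$ pairs of free points $z$ of $T$ and $z'$ of $T'$ with*
$$|x_T(z)|\le CM,\qquad|x_T(z)-x_{T'}(z')|\le C,\qquad|v_T(z)-v_{T'}(z')|\le C/M.\tag{3.2}$$

### 3.2. Proof of Theorem 1.1 assuming Propositions 2.3 and 3.3

By overspill, there is an unlimited $M\le N^{1/20}$ for which Proposition 3.3 holds with some unlimited $R=C$. Restrict $T$ to an internal set of probability at least $1-\epsilon$ on which $\rho_T$ is regular.

Partition this family into $M^{O(1)}$ parts. Choose a part $A$ at random, and then choose $T,T'$ independently in $A$. Almost surely the pair satisfies the conclusion of Proposition 3.3. By Lemmas 2.1 and 3.2, $\rho_T$ and $\rho_{T'}$ then have no common atom at almost every $u$. Averaging, $m_A$ has no atoms for almost every $A$. Taking the trivial partition, $m$ has none either. By (2.2), the family is unpredictable.

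Proposition 2.3 now gives, after letting $\epsilon\to0$,
$$\mathbf E\prod_{(x,v)\in\xi_0}(1-g(x))=\exp\Big(-\mu([0,1])\int g\Big).$$
These identities characterize the Poisson process. The omitted points have intensity tending to zero with $\epsilon_0$, so the first assertion follows.

The number of levels in $[E,E+r]$ is uniformly integrable, since its mean also converges. Let $G_r(E)$ be $1/r$ times the number of these levels that are followed by a gap at most $s$. By the ergodic theorem for $\Pi$,
$$\lim_{r\to\infty}\lim_{N\to\infty}\mathbf E\,|G_r(E)-(1-e^{-s})|=0 .$$
Moving the average over $E$ inside the absolute value, and summing over dyadic ranges, gives the second assertion. ∎

## 4. Proof of Proposition 3.3

Fix a standard integer $j$ and a small standard $\epsilon>0$. In this section $A\lesssim B$ means $A\le N^{O_j(\epsilon)}B$. The *size* of a $j$-jet of a curve is the largest of its coefficients of $t,\dots,t^j$. The jet is *integral* if its coefficients are integers.

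### 4.1. Common integral jets

Let $\mathbb K$ be the field of hyperrationals of height $N^{O(1)}$. Products over $p$ include the real place.

**Lemma 4.1.** *Let $V$ be an irreducible affine variety of dimension $r$ over $\mathbb K$, and let $S\subset V(\mathbb K)$ be internal and Zariski dense. Let $\varpi\ne0$ be a rational $r$-form, and let $\mathcal G\subset\mathbb K(V)$ be finite. Then some $P\in S$, outside any prescribed proper subvariety, satisfies*
$$\mathcal D(P):=\prod_p\ \max_{g_1,\dots,g_r\in\mathcal G}\frac{|(dg_1\wedge\dots\wedge dg_r/\varpi)(P)|_p}{\prod_i\max(1,|g_i(P)|_p)^2}\le N^\epsilon .$$

*Proof.* Let $F_0\subset\mathbb K$ be a finitely generated field of definition for $V$, $\varpi$, $\mathcal G$ and the prescribed subvariety. Let $e_1,\dots,e_d$ be a transcendence basis of $F_0$. For each standard $K$, saturation gives $P_1,\dots,P_K\in S$ that are independent generic points over $F_0$.

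Let $Y/\mathbb Q$ be a smooth projective model of $F=F_0(P_1,\dots,P_K)$ on which all $e_i$ and all $g(P_k)$, $g\in\mathcal G$, are morphisms to $\mathbb P^1$. The inclusion $F\subset\mathbb K$ is a point $P_*$ of $Y$, of height $N^{O(1)}$, that lies on no proper subvariety defined over $\mathbb Q$.

Fix an adelic metric on $K_Y$, and put $\Omega=de_1\wedge\dots\wedge de_d\wedge\varpi(P_1)\wedge\dots\wedge\varpi(P_K)$. Theorem V says that
$$\prod_p\|\Omega(P_*)\|_p^{-1}\le N^{o(1)} .$$
On the other hand, morphisms $f_i:Y\to\mathbb P^1$ satisfy
$$\|df_1\wedge\dots\wedge df_{\dim Y}\|_p\le C_p\prod_i\max(1,|f_i|_p)^2,$$
with $C_p=1$ outside a standard finite set of places.

At each place, apply this to the $e_i$ together with the maximizing tuple for each $P_k$. The Jacobian with respect to $\Omega$ factors over $k$. We obtain $\prod_k\mathcal D(P_k)\le N^{C}$, where $C$ depends on the heights of the $e_i$ but not on $K$. Take $K>C/\epsilon$. ∎

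**Lemma 4.2.** *Suppose that at least $M/C$ pairs of free points satisfy (3.2). Then through one such pair $(z,z')$ there are integral $j$-jets $\zeta,\zeta'$, with $\dot\zeta(0)\ne0$, such that $\Lambda_T\circ\zeta$ has size $\lesssim1$ and $\Lambda_T\circ\zeta-\Lambda_{T'}\circ\zeta'$ has size $\lesssim\theta$.*

*Proof.* After a negligible perturbation, $\theta$ and the coefficients of $\Lambda_T,\Lambda_{T'}$ lie in $\mathbb K$. The values $\Lambda_T(z)$ lie in a square of area $O(M)$. So some square of side $\log N$, with integer centre $w$, accounts for an internal set $S$ of unlimitedly many pairs. On $S$ the four coordinates of
$$y=\big(\Lambda_T(z)-w,\ \theta^{-1}(\Lambda_T(z)-\Lambda_{T'}(z'))\big)/\lfloor\log N\rfloor$$
are bounded.

Let $V\subset\mathbb A^4$ be a component of positive dimension $r$ of the Zariski closure of $S$. Let $\mathcal G$ consist of the four standard coordinates, together with their partial derivatives on $V$ of order at most $j$ with respect to every algebraically independent $r$-tuple among them, and of the same functions formed from $y$. Lemma 4.1 gives a smooth point $P\in S\cap V$ at which all these functions and Jacobians are regular, the nonzero Jacobians do not vanish, and $\mathcal D(P)\le N^\epsilon$.

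First restrict the maxima in $\mathcal D(P)$ to the standard coordinates at finite places, and to $y$ at the real place. By the product formula, the result is comparable to the covolume of the lattice $\mathcal T=T_PV\cap\mathbb Z^4$ in the norm $|dy|$. Freeness shows that all nonzero vectors of $\mathbb Z^4$ have norm $\gtrsim1$. Hence the covolume is $\gtrsim1$.

Two conclusions follow. All successive minima of $\mathcal T$ are $\lesssim1$. Also $\prod_pG_p\lesssim1$, where $G_p\ge1$ is the ratio of the full maximum at $p$ to the restricted one.

At a finite $p$, differentiate with respect to the maximizing standard coordinates. The first derivatives of the other coordinates are $p$-integral. Replacing one entry of the tuple by $g\in\mathcal G$ gives
$$|\partial g|_p\le G_p\max(1,|g|_p)^2 .$$
By induction, all derivatives of the coordinates of order at most $j$ are bounded by $G_p^{2^j}$. Put $q=j!\prod_{p<\infty}G_p^{2^j}\lesssim1$. Then, for every $p$, the variety $(V-P)/q$ is to order $j$ a graph with $p$-integral Taylor coefficients. The same argument at the real place shows that, in the coordinates $y$, $V$ is a graph with Taylor coefficients $\lesssim1$.

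We now construct a jet in $V$ through $P$ whose nonconstant coefficients lie in $q\mathbb Z^4$ and whose image under $y$ has size $\lesssim1$. Start with a shortest nonzero vector of $q\mathcal T$. At each later order, the admissible coefficients form a translate of $T_PV$. It meets $q\mathbb Z_{(p)}^4$ for every $p$, so it contains a coset of $q\mathcal T$ lying in $q\mathbb Z^4$. It also contains a real point that keeps the size $\lesssim1$. Since $q\mathcal T$ has covering radius $\lesssim1$, both requirements can be met at once.

The resulting jet $(\zeta,\zeta')$ has the stated sizes. If $\dot\zeta(0)=0$, freeness would force $\dot\zeta'(0)=0$ as well, contrary to our choice. ∎

### 4.2. Equidistribution of the jets

Let $z=(k,l)$, and let $U=\begin{pmatrix}a&b\\c&d\end{pmatrix}$ satisfy (3.1). Its entries are at most $H=\theta X\log^2N$. Since $\Lambda_T$ is affine in $(k^2,l^2)$,
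$$\Lambda_T(z+Ut)-\Lambda_T(z)=d\Lambda_T(z)\,U\,\Theta(t),\qquad\Theta(t)=t+U^{-1}\Big(\frac{(Ut)_1^2}{2k},\frac{(Ut)_2^2}{2l}\Big).$$
Define $\Xi=\Xi_{z,U}=\Upsilon\circ\Theta$, where
$$\Upsilon(s)=\Big(\int_0^{s_1}\Big(1+\frac{2(Us)_1}k\Big)^{-1/2}\Big(1+\frac{2(Us)_2}l\Big)^{-1/2}ds_1,\ s_2\Big).$$
Then $\Xi$ preserves area, and the Taylor coefficients of $\Upsilon-\mathrm{id}$ are $\lesssim\theta$.

Let $G$ be the nilpotent group of area-preserving $j$-jets tangent to the identity, and let $\Gamma$ be its lattice of integral jets. Its Lie algebra consists of the Hamiltonians of degrees $3,\dots,j+1$. The cubic ones generate it, since in each degree their brackets span a nonzero $\mathrm{SL}_2$-invariant subspace. Hence the horizontal characters of $G/\Gamma$ are linear forms in the quadratic part of the jet, with bounded denominators.

We use Green and Tao [GT, Theorem 2.9]. Let $n\mapsto\mathsf g(n)\in G$ be polynomial of bounded degree, and suppose that $(\mathsf g(n)\Gamma)_{n\le Y}$ is not $\delta$-equidistributed for test functions of Lipschitz norm one. Then some nontrivial horizontal character $\chi$, of modulus $\delta^{-O(1)}$, satisfies
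$$Y^i\,\|\partial^i(\chi\circ\mathsf g)(0)\|_{\mathbb R/\mathbb Z}\le\delta^{-O(1)}\qquad(i\ge1),\tag{4.1}$$
where $\partial$ is the difference operator.

**Lemma 4.3.** *There is $c_j>0$ such that the following holds for all but $O(H^2X^{-c_j})$ matrices $U$ with entries at most $H$. For every $l\asymp X$, the sequence $k\mapsto\Xi_{z,U}\Gamma$ is $X^{-c_j}$-equidistributed on every interval of length $X^{0.9}$ with $k\asymp X$.*

*Proof.* The coefficients of $\Xi$ are polynomials in $1/k$. Replace $1/k$ by its Taylor polynomial of large bounded degree. This gives a polynomial sequence in $G$ and moves each $\Xi\Gamma$ by $O(1/X)$.

The quadratic part of $\Xi$ is
$$\frac1{2k}\big[(at_1+bt_2)^2(d,-c)+O(H)\big]$$
plus a term independent of $k$, and the bracket does not depend on $k$. Using $c=(ad-1)/b$, we get $\chi(\Xi)=P/k+\mathrm{const}$. Here, up to a fixed denominator,
$$P=\frac db\,f(a,b)+O\Big(|\chi|\Big(H+\frac{H^2}{|b|}\Big)\Big),$$
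where $f$ is a nonzero integral binary cubic form determined by $\chi$.

The inequalities $|b|,|d|\ge HX^{-1/20}$ and $|f(a,b)|\ge H^3X^{-3/20}$ exclude $O(H^2X^{-1/20})$ possible rows. A row of length $h$ has $O(H/h)$ completions, so they exclude $O(H^2X^{-1/40})$ matrices. Take $\delta$ to be a small negative power of $X$, and make these exclusions for all characters of modulus $\delta^{-O(1)}$.

For the remaining matrices, $X^{2.5}\le|P|\le X^{3.5}$. The third difference of $P/k$ is then $\gg X^{-1.5}$ and $\ll X^{-0.5}$. This contradicts (4.1) with $Y=X^{0.9}$. ∎

### 4.3. Conclusion of the proof

Fix a real jet $s$ of size $\lesssim1$. Say that a free point $z$ of $T$ *fits* $s$ if, for some integral jet $\zeta$ through $z$ with $\dot\zeta(0)\ne0$, the jet $\Lambda_T\circ\zeta-s$ has size $\lesssim\theta$.

In that case, let $\mathsf g$ represent $\Xi\Gamma$ in a bounded fundamental domain. Then $\mathsf g\circ\mathsf c-As$ has size $\lesssim\theta$, for some matrix $A$ of norm $\lesssim1$ and some integral jet $\mathsf c$ through $0$ with $\dot{\mathsf c}(0)\neq0$. There are $\lesssim1$ choices of $\mathsf c$, and $\lesssim\theta^{-4}$ choices of $A$ at precision $\theta$.

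Write $\mathsf g=\exp\sum_{i=2}^jW_i$, with $W_i$ a divergence-free vector field of degree $i$. The coefficient of $t^i$ in $\mathsf g\circ\mathsf c$ is $W_i(\dot{\mathsf c}(0))$ plus terms involving only $W_2,\dots,W_{i-1}$. Evaluation at a nonzero vector maps these fields onto $\mathbb R^2$. So the possible $\mathsf g$, together with their $\theta$-neighbourhood, have measure $\lesssim\theta^{2(j-1)-4}$. If $\sigma$ is small in terms of $j$, Lemma 4.3 shows that $\lesssim NH^2\theta^{2j-6}$ pairs $(z,U)$ can occur.

Fix such a pair. If (3.1) holds, some column $h$ of $U$ has $|h_1|\gtrsim\theta X$ and $|\alpha kh_1+lh_2|\lesssim1/\theta$. This confines $\alpha$ to a set of measure $\lesssim H^{-2}$. Given $\alpha$, the event $|x_T(z)|\le CM$ has probability $O(M/N)$. Hence $T$ has a point that fits $s$ and satisfies $|x_T|\le CM$ with probability $\lesssim M\theta^{2j-6}$.

On average, $T'$ has $O(M)$ points with $|x_{T'}|\le2CM$. Through each free one pass $\lesssim1$ integral jets $\zeta'$ for which $\Lambda_{T'}\circ\zeta'$ has size $\lesssim1$. By Lemma 4.2, the probability of failure in Proposition 3.3 is $\lesssim M^2\theta^{2j-6}=M^{5-j}$. Choose $j\ge R+6$, then $\sigma$, then $\epsilon$. ∎

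## 5. Proof of Proposition 2.3

### 5.1. Preliminary lemmas

For regular $\rho,m$, write
$$f=\rho-m,\qquad f_v=\rho_v-m_v,\qquad f^c=\rho^c-m^c,\qquad|f|^2=\sum_vf_v^2,\qquad y_v=\frac{f_v}{1-m_v}.$$
Given a threshold $0<t\le\frac18$, call $v$ *heavy* if $m_v>t$. Define a remainder and a cost by
$$R(\rho,m)=\Phi_\rho-\Phi_m\Big(1-f^c-\sum_vy_v+\sum_{v<v'\text{ heavy}}y_vy_{v'}\Big),$$
$$V(\rho,m)=V_0+\sum_{m_v=0}\rho_v,\qquad V_0=\sum_v\big(\rho_v^{3/2}-m_v^{3/2}-\tfrac32m_v^{1/2}f_v\big).$$
We have $\overline V\ll1$ and $\overline{|R|}\ll_t1$, and
$$V_0\asymp\sum_v(\rho_v^{3/4}-m_v^{3/4})^2,\qquad\overline{|f|^2}\ll\overline{V_0}\ll\overline{|f|^2}^{\,1/2}.\tag{5.1}$$

Call the pair *balanced* if $\overline{\sum_{\rm heavy}f_v}=0$. Equivalently, the horizontal averages of this field tend to zero almost everywhere, so Lemma 2.2 applies to this property.

**Lemma 5.1.** *For every $\epsilon>0$ there are $t,\delta>0$ such that balanced pairs satisfy $\overline{|R|}\le\epsilon\overline{V_0}$ at almost every $\omega$ with $\overline{|f|^2}\le\delta$.*

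*Proof.* Fix $\omega$, write $\mathbb E$ for the conditional expectation, and put $e=\mathbb EV_0$. Divide the slopes into three classes:

1. the heavy ones;
2. those with $m_v\le t$ and $\rho_v\le2t$, together with the diffuse part;
3. the remaining ones, $n_3$ in number.

Let $\Phi_i$ be the value of $\Phi$ after $m$ has been replaced by $\rho$ in the first $i$ classes, and let $Z_i=\log(\Phi_{i-1}/\Phi_i)$. Let $Y_i$ be the sum of the $y_v$ over class $i$, with $f^c$ included in $Y_2$.

We have $\mathbb En_3\ll_te$ and $\mathbb E\sum_2f_v^2\ll\sqrt t\,e$. The total of $f$ has mean zero, and so has its sum over class 1. Also $\log\frac{1-m_v}{1-\rho_v}=f_v+O((m_v+\rho_v)|f_v|)$. Hence (2.1) gives
$$\mathbb EZ_1^2\ll e,\qquad\mathbb EZ_2^2\ll\sqrt t\,e+O_t(e^2),\qquad\mathbb EY_3^2\ll e+O_t(e^2).$$

Suppose there are $n$ heavy slopes, and let $s$ be the second largest $|y_v|$ among them. The terms of degree at least three in $\Phi_1=\Phi_0\prod_1(1-y_v)$ have sum $O_t(1)$, since $\Phi_0\le(1-t)^n$. For the same reason, their sum is $O_t(s|f|^2)$ if $s\le t/4$. By (2.1), the event $s>s_0$ has probability $O(e^2/s_0^4)$. So these terms contribute $o(e)$ as $e\to0$ with $t$ fixed.

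The rest of $R$ is bounded using
$$|\Phi_2-\Phi_1+\Phi_0Y_2|\le Z_2^2+|Z_1Z_2|+|Z_2-Y_2|,$$
$$|\Phi_3-\Phi_2+\Phi_0Y_3|\le n_3(n_3-1)+(|Z_1|+|Z_2|)Y_3 .$$
Here $|Z_2-Y_2|\ll\sum_2f_v^2$. By (2.1), $\mathbb En_3(n_3-1)\ll_te^2$ and $\mathbb E|Z_1|Y_3\ll\mathbb E\sum_1|f_v|\cdot\mathbb En_3\ll_te^{3/2}$. Cauchy–Schwarz handles the other products. Altogether $\mathbb E|R|\ll t^{1/4}e+o(e)$. ∎

From now on, "almost everywhere" refers to the weight $\phi$, and $W$ is an internal real function with $|W|\le1$. Call a family *steady* if $\|m_A-m\|\approx0$ for every internal $A$ of non-infinitesimal probability. By (2.2), such an $m_A$ has the same atoms and diffuse mass as $m$. Unpredictable families are steady.

**Lemma 5.2.** *In a steady family, almost every pair $(\rho,m)$ is balanced, and independent members satisfy $\overline{\sum f_vf'_v}=0$. Moreover $\mathbf ER(\rho,m)=\mathbf E\Phi_\rho-\Phi_m$. For every regular $m_0$ and almost every $\rho$,*
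$$\overline{V(\rho,m_0)}=\overline{V(\rho,m)}+\overline{V(m,m_0)},\tag{5.2}$$
*and the same identity holds for $WR$.*

*Proof.* For any fixed square-integrable array $a_v(u)$, the number $\langle\sum f_va_v\rangle$ has mean zero on every subfamily of positive probability. So it vanishes almost surely. Multiplying $a$ by functions of $\omega$ gives $\overline{\sum f_va_v}=0$. This proves the first sentence.

Take $a_v=f'_v$ on the heavy slopes of $m_0$, and $a_v=0$ elsewhere. By (2.1), the sum of $f_vf_{v'}f'_vf'_{v'}$ over distinct heavy $v,v'$ has conditional mean zero. Averaging over $\rho$ and $\rho'$ shows that $\mathbf Ef_vf_{v'}=0$ for these slopes. Together with $\mathbf Ef_v=\mathbf Ef^c=0$, this gives the formula for $\mathbf ER$, and it gives both identities in expectation. They hold in expectation on every subfamily of positive probability, and hence almost surely. ∎

**Lemma 5.3.** *Let $K$ be unlimited. Every family has an unpredictable subfamily of probability at least $M^{-K^2}$, and a steady one of probability at least $2^{-K^2}$. Both can be chosen by an internal rule.*

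*Proof.* Let $D=M$ or $D=2$. Pass to a subfamily of relative probability at least $D^{-K}$ whenever this increases $\|m\|^2$ by $K^{-1/2}$. The process stops within $K$ steps. After that, every partition into $D^{O(1)}$ parts satisfies
$$\sum_A\mathbf P(A)\|m_A-m\|^2=\sum_A\mathbf P(A)\|m_A\|^2-\|m\|^2\approx0.\qquad∎$$

### 5.2. A tree of weights

Fix a large standard $L$. A *node* is the density of a sum of $L$ independent random vectors, each uniform on an axis-parallel square of side $r$ or $r/2$. Its four *children* arise by replacing one largest square with one of its quarters. A node is the average of its children, so $\langle F\rangle$ is a martingale along a random path of descendants.

We attach to a node the frame given by its mean and standard deviation. By the local central limit theorem, in that frame it is within $o_L(1)$ in $L^1$ of the standard Gaussian, and also of each of its children.

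**Lemma 5.4.** *Let $F\ge0$ be a line field whose density satisfies $0\le h\ll1$ and*
$$h(\cdot,\cdot,\tau)\ll(1+|\tau-\tau_0|)^2\int_{\tau_0-1}^{\tau_0+1}h(\cdot,\cdot,\tau')\,d\tau'\tag{5.3}$$
*for all $\tau,\tau_0$. Then on every node, $\phi\{\overline F>\delta\}\ll_\delta\langle F\rangle^{1+c}+o_L(1)$, where $c=c(\delta)>0$.*

*Proof.* We may assume that $\phi$ is Gaussian. For a line at distance $d$ from the origin, put $w=e^{-d^2/2}$, and let $h_0$ be the integral in (5.3) centred at its nearest point to the origin. Then $\langle F\rangle\gg\int h_0w$, integrated over lines.

If $\overline F(\omega)>\delta$, the pairs of lines through $\omega$ whose slopes differ by $\gg\delta$ contribute at least $\delta^2/2$ to $\overline F^2$. Each such pair satisfies $|\omega|^2\ge(\frac12+2c)(d^2+d'^2)$. Hence (5.3) and Hölder's inequality give
$$\phi\{\overline F>\delta\}\ll_\delta\Big(\int h_0w^{1/2+c}\Big)^2\ll_\delta\Big(\int h_0w\Big)^{1+c}.\qquad∎$$

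Call $\rho$ and $\rho'$ *aligned* if, for almost every $u$, almost every pair of their lines near $u$ with $v\approx v'$ has $M(v-v')\approx0$. By Lemmas 2.1 and 2.2, any two regular configurations become aligned on almost every frame of infinitely smaller scale.

### 5.3. The extremal ratio

Let $\kappa$ be the supremum of
$$\mathbf E\langle W(\Phi_\rho-\Phi_m)\rangle\big/\mathbf E\langle V(\rho,m)\rangle$$
over all $W$ and all families that are unpredictable on a ball and have nonzero denominator. Lemmas 5.1 and 5.2 show that the numerator is always $\ll$ the denominator. So $\kappa<\infty$, and Proposition 2.3 is the assertion that $\kappa=0$.

Suppose that $\kappa>0$. Take $t,\delta$ from Lemma 5.1 with $\epsilon=\kappa/2$, and define the *defect*
$$\Delta(\rho,m)=\kappa V(\rho,m)-WR(\rho,m).$$
Unpredictability passes to subfamilies of positive probability and to balls of comparable size inside the support of $\phi$. Hence
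$$\overline{\Delta(\rho,m)}\ge0\quad\text{almost everywhere, in every unpredictable family.}\tag{5.4}$$
Also, for balanced pairs,
$$\overline\Delta\ge\tfrac\kappa2\overline V\quad\text{wherever }\overline{|f|^2}\le\delta.\tag{5.5}$$

**Lemma 5.5.** *There is $0<\eta<\delta/3$ with the following property. Let $\epsilon>0$, and let $L$ be large in terms of $\epsilon$. On any node, $\|\rho-m\|^2\le4\eta$ implies*
$$\langle\Delta(\rho,m)\rangle\ge\tfrac\kappa4\langle V(\rho,m)\rangle-\epsilon$$
*in each of two cases:*

(a) *the pair is balanced, and $m$ is aligned with $m+\rho$;*

(b) *$\rho$ is almost any member of a steady family with mean $m$, each of whose members is aligned with itself.*

*Proof.* By (5.5), it suffices to bound $\phi\{\overline{|f|^2}>\delta\}$ by $o_\eta(1)\langle V\rangle+o_L(1)$.

(a) On a cluster of positive $m$-mass, both profiles are independent of $\tau$, up to a common translation. Any other cluster contributes an amount comparable to its $\rho$-mass to the density of $V$, at every $\tau$. So $V$ satisfies (5.3). The measure in question is therefore $\ll\min(\eta,\langle V\rangle^{1+c})+o_L(1)$, which suffices.

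(b) By restricting to a subfamily on which the inequality fails, it is enough to prove it in expectation when all members have $\|f\|^2\le4\eta$. For independent members $\rho,\rho'$, put $F=\sum(\rho_v^{3/4}-\rho_v'^{3/4})^2$. By Lemma 5.2 and (5.1),
$$\overline F\gg\overline{|f|^2},\qquad\langle F\rangle\ll\langle V_0(\rho,m)+V_0(\rho',m)\rangle\ll\sqrt\eta .$$
In each cluster, each of the two profiles moves by a translation linear in $\tau$. So the cluster contributes $d(\tau)^2$ to the density of $F$, where $d(\tau)=\|G(\cdot+a\tau)-G'\|_{L^2(\mathbb R)}$ for some $G,G',a$. Since
$$d(\tau_1+\tau_2-\tau_3)\le d(\tau_1)+d(\tau_2)+d(\tau_3),$$
condition (5.3) holds. Now apply Lemma 5.4. ∎

A *$(w,\epsilon)$-family* is an unpredictable family on a node, together with a function $W$, such that for every member $\rho+m$ is aligned with itself and
$$\|\rho-m\|^2\ge3\eta,\qquad\langle V(\rho,m)\rangle\le w,\qquad\langle\Delta(\rho,m)\rangle\le\epsilon .$$

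**Lemma 5.6.** *Suppose that, in some unpredictable family, the inequalities $\overline{|f|^2}>3\eta$, $\overline V<w$ and $\overline\Delta<\epsilon$ hold on a set of $(\rho,\omega)$ of positive measure. Then a $(w,\epsilon)$-family exists.*

*Proof.* Place a node of scale $rM$ at a random point. By overspill, if $r$ is a large enough infinitesimal, the three averages over this node almost surely equal the three conditional expectations at the point. Squared norms grow by at most $O(r^{-2})$, so unpredictability survives too.

By Lemmas 2.1 and 2.2, almost every member is regular on the new frame and has the required alignment. Fix a suitable point and an internal subfamily of positive probability with all these properties. Its mean has the same atoms as $m$ and is $\ll m$ as a measure, so it is aligned as well. ∎

Let $w_0$ be a strict upper bound for $\overline V$. Then $(w_0,\epsilon)$-families exist for every $\epsilon>0$. Otherwise Lemma 5.6 and (5.5) would give $\overline\Delta\ge\min(\kappa/2,\epsilon/w_0)\overline V$ in all unpredictable families, contrary to the definition of $\kappa$.

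### 5.4. Descent

**Lemma 5.7.** *There is $c_1>0$ such that the following holds for small $\epsilon$, for $L$ large in terms of $\epsilon$, and for $w\le w_0$. If a $(w,\epsilon)$-family exists, then so does a $(w-c_1,2\epsilon^{1/4})$-family.*

Starting from a small enough $\epsilon$, we can apply this lemma until the cost is negative. That contradiction will prove Proposition 2.3.

*Proof.* By repeating members, we may assume that the family is uniformly distributed. Let $\phi_0$ be its node and $M$ its scale. By overspill, there is an unlimited $K$ such that unpredictability holds for partitions into $Q^5$ parts, where $Q=M^{K^3}$.

Let $C_0$ bound the norm of a difference of two regular configurations on any node. Take $L$ so large that passing to a child changes inner products of such differences by at most $\eta/2$. Using (2.2) and (5.1), choose $c_1$ so that $\|\rho-m\|\ge\eta/C_0$ implies $\langle V(\rho,m)\rangle\ge4c_1$.

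For a node $\psi$, put
$$\pi_\psi(\rho)=\mathbf P\{\rho':\ \|f'\|_\psi\le C_0,\ (f,f')_\psi>\eta\}.$$
Almost every $\rho$ has $\pi_{\phi_0}(\rho)\le Q^{-4}$. Otherwise, sample $Q^{9/2}$ members $\rho'$ and partition the family according to the first one that satisfies the displayed conditions. The parts that receive a label have positive total probability, and each has $\|m_A-m\|\ge\eta/C_0$. This contradicts unpredictability.

*Step 1: a stopped path.* Choose $\rho$ and a path $\phi_0,\phi_1,\dots$ of descendants at random. Stop when $\pi_{\phi_i}(\rho)>Q^{-1}$, or when the scale falls below $\log\log M$. Paths have length $O(\log M)$, so there are $M^{O(1)}$ of them.

By Lemmas 2.2 and 5.2, almost surely the regularity, alignment and balance of $(\rho,m)$ hold at every node of the path. We restrict to an internal event, of probability as close to one as we like, on which they hold and on which $\pi_{\phi_0}\le Q^{-4}$. Call $\rho$ *admissible* for $\phi_0,\dots,\phi_i$ if this event contains $\rho$ with a path that begins in this way and has not stopped before $i$.

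**Claim.** Let $(A_s)$ be an internal collection of disjoint sets of admissible members, of total probability at least $Q^{-1/2}$. Then $\langle\Delta(m_{A_s},m)\rangle_{\phi_i}\ge-2\epsilon$ for some $s$.

By Lemma 5.3, there is a union $B$ of some of the $A_s$, with $\mathbf P(B)\ge Q^{-3/4}$, over which the $m_{A_s}$ form an unpredictable family. The path did not stop at $\phi_{i-1}$, so almost all pairs in $B$ have $(f,f')_{\phi_i}\le2\eta$. For $i=0$ this follows from the bound on $\pi_{\phi_0}$. Hence $\|m_B-m\|^2_{\phi_i}\le3\eta$.

Balance and alignment with $m$ are preserved by averaging. So Lemma 5.5(a) gives $\langle\Delta(m_B,m)\rangle\ge-\epsilon$. By (5.2) and (5.4), the mean of $\langle\Delta(m_{A_s},m)\rangle$ over $B$ is at least as large. This proves the claim.

*Step 2: a fixed path with small defect.* Apply the claim to singletons, and sum over the possible paths. It shows that almost surely the martingale $\langle\Delta(\rho,m)\rangle_{\phi_i}$ is at least $-2\epsilon$ up to and including the stopping time. It starts at a value at most $\epsilon$, so it exceeds $\sqrt\epsilon$ with probability at most $3\sqrt\epsilon$.

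The nonnegative martingale $\langle V(\rho,m)\rangle_{\phi_i}$ ends at a value at most $w+c_1$ with probability at least $c_1/(w_0+c_1)$. By pigeonholing, we obtain one path, ending at a node $\phi_*$, and an internal set $\mathcal R$ of admissible members that stop there, such that $\mathbf P(\mathcal R)\ge M^{-O(1)}$ and
$$\langle\Delta(\rho,m)\rangle_{\phi_i}\le\sqrt\epsilon\ \text{ for all }i,\qquad\langle V(\rho,m)\rangle_{\phi_*}\le w+c_1\qquad(\rho\in\mathcal R).\tag{5.6}$$

*Step 3: covering.* Put $J=2^{K^2+K}$. Call a $J$-element subset of $\mathcal R$ *bad* at $\phi_i$ if all its mutual distances there lie in $[\sqrt\eta/4,\sqrt\eta]$.

By Lemma 5.3, a bad set contains a steady subset $A$ with unlimitedly many elements. Its members are within $\sqrt\eta$ of $m_A$, and their mean squared distance from $m_A$ is $\gg\eta$. By Lemma 5.5(b), the mean of $\langle\Delta(\rho,m_A)\rangle$ over $A$ is $\gg\kappa\eta$. So (5.2) and (5.6) give $\langle\Delta(m_A,m)\rangle<-2\epsilon$.

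By the claim, a maximal disjoint collection of bad sets at $\phi_i$ has probability at most $JQ^{-1/2}$. Remove one such collection for each $i$. This removes a negligible part of $\mathcal R$, and no bad set remains.

Now every subset of $\mathcal R$ of diameter at most $\sqrt\eta$ at $\phi_i$ is covered by $J$ sets of diameter at most $\sqrt\eta/2$. These have diameter at most $\sqrt\eta$ at $\phi_{i-1}$. Going back to $\phi_0$ costs a factor $J^{O(\log M)}\le Q$.

At $\phi_0$, two members at distance at most $\sqrt\eta$ have $(f,f')>\eta$, since both squared norms are at least $3\eta$. So a subset of $\mathcal R$ of this diameter has probability at most $Q^{-4}$. Therefore
$$\text{every internal subset of }\mathcal R\text{ of diameter}\le\sqrt\eta\text{ at }\phi_*\text{ has probability}\le Q^{-3}.\tag{5.7}$$

*Step 4: a cheaper family.* On a node of scale $r\le\log\log M$, the fields $S_\rho$ and their gradients are $O(r)$. So they are covered by at most $M$ sets of diameter $\sqrt\eta$. By (5.7), $\phi_*$ is not such a node. Hence $\pi_{\phi_*}>Q^{-1}$ on $\mathcal R$.

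By Fubini, any internal set comprising at least half of $\mathcal R$ has a subset of relative probability at least $Q^{-1}$ on which $(f,f')_{\phi_*}>\eta$ for one fixed $f'$ of norm at most $C_0$. Lemma 5.3 refines this subset to a family $A$ that is unpredictable on $\phi_*$, with
$$\mathbf P(A)\ge Q^{-2},\qquad\|m_A-m\|_{\phi_*}\ge\eta/C_0 .$$
Extract disjoint sets of this kind until half of $\mathcal R$ is covered. By the claim, one of them has $\langle\Delta(m_A,m)\rangle_{\phi_*}\ge-2\epsilon$. By (5.2), (5.6) and (5.7), almost every $\rho$ in this $A$ satisfies, at $\phi_*$,
$$\langle\Delta(\rho,m_A)\rangle\le3\sqrt\epsilon,\qquad\langle V(\rho,m_A)\rangle\le w-3c_1,\qquad\|\rho-m_A\|^2\ge\eta/4 .$$

Finally, follow a random path from $\phi_*$ through its descendants of standard depth. These three quantities converge to the corresponding conditional expectations at a random point $\omega$. The first is a nonnegative martingale by (5.4), so it stays at most $\epsilon^{1/4}$ with probability at least $1-3\epsilon^{1/4}$.

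On that event, Lemma 5.5(b) keeps the third quantity out of $[\eta/4,4\eta]$. It starts at least $\eta/4$ and moves by at most $\eta/2$ per step, so it stays above $4\eta$. The limit of the second quantity is less than $w-c_1$ with probability at least $c_1/w_0$. For small $\epsilon$ these two events meet in a set of positive measure, and Lemma 5.6 completes the proof. ∎

## 6. Proofs of Theorem 1.2 and Theorem 1.3

### 6.1. Proof of Theorem 1.2

We must show that distant levels do not shift the coupling; compare Aizenman and Warzel [AW]. For $\operatorname{Im}z>0$,
$$F_\alpha(z)-i\pi=\int_0^\infty\frac{d\mathcal N(t)-dt}{t-z}.$$
Take $z=E+ir$ with $r$ fixed. The range $t>4N$ contributes $O(N^{-1/2})$. Let $G(z)$ be the rest of the integral.

Cut $[0,4N]$ into intervals of length $\sqrt r$, using a randomly shifted partition. By Theorem 1.1 and uniform integrability, the number of levels in an interval differs from its length by $O(r^{1/4})$ on average. Hence the mean over $\alpha$ of $\int_{\mathbb R}|\operatorname{Im}G(E+ir)|\,dE$ is $O(r^{-1/4}N)$. Kolmogorov's weak-type inequality for the conjugate function then controls $\operatorname{Re}G$. Thus $F_\alpha(E+ir)\to i\pi$ in probability, as $N\to\infty$ and then $r\to\infty$.

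Next,
$$F_\alpha(E+w)-F_\alpha(E+ir)=\int\frac{(w-ir)\,d\mathcal N(t)}{(t-E-w)(t-E-ir)}+o(1).$$
For bounded $w$, the range $|t-E|>Y$ contributes $O_r(1/Y)$ in mean. So Theorem 1.1 implies that $F_\alpha(E+w)$ converges in law, jointly with its poles and locally uniformly away from them, to the principal value of $\sum_{x\in\Pi}(x-w)^{-1}$.

The limit is strictly increasing between poles, so the solutions of $F_\alpha=\gamma$ converge as well. Attach to each pole the gap that contains it. By the Mecke formula, a typical gap of the limit has law $P_\gamma$. The limit is a factor of $\Pi$ and hence ergodic, so the last paragraph of Section 3.2 gives convergence in measure.

For the repulsion bound, let $w_-<0<w_+$ be the solutions adjacent to $0$, and suppose that $w_+-w_-\le s\le\frac12$. They satisfy
$$\sum_{x\in\Pi}\frac1{x-w_\pm}-\gamma=\frac1{w_\pm}.$$
The supremum over $|w|\le\frac12$ of the contribution of $\gamma$ and of the points $|x|>1$ has finite second moment. So it exceeds $1/(2s)$ with probability $O(s^2)$. Otherwise,
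$$\sum_{0<x\le1}\frac1x\ge\frac1{4s}\qquad\text{and}\qquad\sum_{-1\le x<0}\frac1{|x|}\ge\frac1{4s}.$$
These two events are independent. Each has probability $O(s)$, as we see by excluding points within $4s$ of $0$ and applying Chebyshev's inequality. ∎

### 6.2. Proof of Theorem 1.3

Take $T=(\alpha,E)\in[1,2]\times[0,1]$ and $X=N$. For $z=(k,l)$ with $\epsilon_0N\le k\le N$ and $l\in\mathbb Z$, put
$$x_T=N(\alpha k^2-l-E),\qquad v_T=k^2/N^2,\qquad d\mu=\frac{dv}{2\sqrt v}\ \text{ on }[\epsilon_0^2,1].$$
Moving $u$ translates $T$ by $(u_2/N^3,u_1/N)$. We repeat Sections 3 and 4 with the following changes.

In Lemma 3.1 the moments are immediate, since $(\alpha k^2-E,\ \alpha k'^2-E)$ is uniform modulo one for $k\ne k'$.

In Lemma 3.2, a point that is not free gives $0<|h_1|\ll\epsilon\theta N$ and $\|2\alpha kh_1\|_{\mathbb R/\mathbb Z}\ll\epsilon/(\theta N)$. These $\alpha$ again have measure $O(\epsilon^2)$. Given $k$ and $\alpha$, some $l$ has $|x_T|\le CM$ with probability $O(M/N)$.

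Section 4.1 is unchanged. In Section 4.2 the terms involving $1/l$ disappear from $\Theta$ and $\Upsilon$, so $\Xi$ depends only on $(k,U)$. The rows of $U$ are now bounded by $H$ and $HN$, which gives $O(H^2N)$ matrices. Requiring $|d|\ge HNX^{-1/20}$, we find that $X^{3.5}\le|P|\le X^{4.5}$ outside a power-saving proportion of them. So Lemma 4.3 follows using the fourth difference in place of the third.

In Section 4.3 we count pairs $(k,U)$, of which $\lesssim N\cdot H^2N\,\theta^{2j-6}$ can occur. Each confines $\alpha$ to a set of measure $\lesssim(H^2N)^{-1}$. The resulting bound is the same as before, and Section 3.2 completes the proof. ∎
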